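# Out(F_N) has finite asymptotic dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the outer automorphism group of a free group of rank $N\ge2$ has asymptotic dimension at most $(3N^2+N)/2-6$. The proof applies the edge count by which Coulbois and Hilion bound the number of ergodic currents dual to a tree to a canonical sequence of Stallings folds.

## 1. Introduction

Mapping class groups have finite asymptotic dimension by Bestvina, Bromberg and Fujiwara [BBF], and Behrstock, Hagen and Sisto [BHS] gave a quadratic bound. The analogous question for $\mathrm{Out}(F_N)$ is described as "wide open" in [BHW]. The answer is classical for $N\le2$, where the group is virtually free. To my knowledge it was unknown for every $N\ge3$. The best previous results were these.

- Bestvina, Guirardel and Horbez [BGH] proved that $\mathrm{Out}(F_N)$ is boundary amenable, and hence satisfies the Novikov conjecture on higher signatures. Boundary amenability is a consequence of finite asymptotic dimension [HR] and does not imply it.
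- Bestvina, Horbez and Wade [BHW] bounded the topological dimensions of the boundaries of the free factor, intersection and cyclic splitting graphs.

**Theorem.** For every $N\ge2$,
$$\operatorname{asdim}\mathrm{Out}(F_N)\le \frac{3N^2+N}{2}-6 .$$

The same bound plus one follows for $\mathrm{Aut}(F_N)$. We do not claim sharpness: free abelian subgroups give the lower bound $2N-3$.

The spine of Outer space is a cocompact classifying space for proper actions [CV, KV]. Bartels and Rosenthal [BR] proved the following conclusion for all groups that have such a space and finite asymptotic dimension.

**Corollary.** Let $\Gamma$ have finite index in $\mathrm{Out}(F_N)$. For every ring $\Lambda$, the assembly map $H_*^\Gamma(\underline E\Gamma;\mathbf K_\Lambda)\to K_*(\Lambda[\Gamma])$ is split injective. So is the assembly map in $L^{\langle-\infty\rangle}$-theory, if $\Lambda$ has an involution and $K_{-i}(\Lambda[H])=0$ for all finite $H\le\Gamma$ and all large $i$.

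**The idea.** Coulbois and Hilion [CH] study a tree through an induction that produces a sequence of graphs of rank $N$. The data at earlier stages are non-negative combinations of the data on the at most $3N-3$ generalized edges of a single later graph. This bounds the number of ergodic currents, however long the induction runs.

We use the same principle with supports in place of weights. We fold a fixed rose to a marked graph $S$ by a deterministic rule. At each of many scales, we record the word of free splittings produced by the folds that are significant at that scale. A small change of $S$ shifts the scale slightly (Lemma 7). The edge count shows that the word changes at no more than $3N-4$ scales (Lemma 8). Hence at some scale the entire word is insensitive to small changes of $S$. This covers the spine by $3N-3$ sets, each of which maps to a tree of stabilizers of free splittings, and we conclude by induction on $N$.

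Folds are due to Stallings [St]. Pushing a fold sequence through a collapse is the combing of Handel and Mosher [HM]. The two lemmas of Section 2 adapt arguments from [BD1] and [BDLM].

## 2. Two lemmas on asymptotic dimension

An *$s$-chain* is a sequence of points with consecutive distances at most $s$. The *$s$-components* of a set are its classes under $s$-chains within the set. A metric space has $\operatorname{asdim}\le n$ if, for every $s$, it is a union of $n+1$ sets whose $s$-components have diameter at most some $B(s)$. A family of spaces has $\operatorname{asdim}\le n$ *uniformly* if one function $B$ works for all of them. We use the following known facts.

**(D1)** Asymptotic dimension is a coarse invariant and is monotone under inclusion. For a finite union it is the maximum over the pieces. It is at most $1$ for trees, equals $D$ for $\mathbb Z^D$, and is subadditive under extensions of countable groups [BD2, BDLM].

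**(D2)** If $\operatorname{asdim}Y\le n<m$, then for every $s$ there are $Y^1,\dots,Y^m\subset Y$, with uniformly bounded $s$-components, such that each point lies in all but at most $n$ of them [BDLM, Theorem 2.4].

**(D3)** Let $W\to T$ be a Lipschitz map of metric spaces. If, for each $k$, the preimages of the balls of radius $k$ have $\operatorname{asdim}\le n$ uniformly, then $\operatorname{asdim}W\le n+\operatorname{asdim}T$ [BDLM, Section 4].

In this section $(X,d)$ is the vertex set of a connected graph of bounded degree.

Let $T$ be the vertex set of a tree, and let $(P_w)_{w\in T}$ be subsets of $X$ with a common point. The associated *tree of spaces* is $W=\{(w,x):x\in P_w\}$. It has the path metric generated by two kinds of moves:

- from $(w,x)$ to $(w,y)$, with length $d(x,y)$;
- from $(w,x)$ to $(w',x)$, with length $1$, when $w$ and $w'$ are adjacent.

The projections of $W$ to $T$ and to $X$ are $1$-Lipschitz. In particular, the fibre over $w$ is isometric to $P_w$.

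**Lemma 1.** If the sets $P_w$ have $\operatorname{asdim}\le n$ uniformly, then $\operatorname{asdim}W\le n+1$.

*Proof.* Let $W(w,k)$ be the preimage of the $k$-ball about $w$. By (D3) it suffices to show that, for each $k$, these sets have $\operatorname{asdim}\le n$ uniformly, with some function $B_k$. The case $k=0$ is the hypothesis.

Let $k\ge1$ and fix $s$. Let $A$ be the set of points of $W(w,k)$ within $s$ of $W(w,k-1)$, and let $C$ be its complement in $W(w,k)$. A path between points of $C$ in different fibres passes through $W(w,k-1)$, so it has length greater than $s$. Hence $C=C^0\cup\dots\cup C^n$, where the $s$-components of each $C^j$ have diameter at most $B_0(s)$.

Put $s'=B_0(s)+2s$. Pull back a cover of $W(w,k-1)$ by a nearest-point map. This gives $A=A^0\cup\dots\cup A^n$, where the $s'$-components of each $A^j$ have diameter at most $B'=B_{k-1}(s'+2s)+2s$. Along an $s$-chain in $A^j\cup C^j$, successive visits to $A^j$ are at most $s'$ apart. So we can take $B_k(s)=B'+2s'$. ∎

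**Lemma 2.** Fix $D,n\ge0$. Suppose that for every integer $r\ge1$ there are non-empty sets $U_0,\dots,U_D$ covering $X$, a metric space $W$ with $\operatorname{asdim}W\le n$, maps $\iota_0,\dots,\iota_D:X\to W$, and a constant $L$ such that:

1. $d(x,y)\le d_W(\iota_px,\iota_py)$ for all $x,y,p$;
2. $d_W(\iota_px,\iota_py)\le L$ whenever $x\in U_p$ and $d(x,y)\le r$.

Then $\operatorname{asdim}X\le D+n$.

*Proof.* Fix an integer $s\ge1$ and put $m=D+n+1$. Give
$$Y=\{y\in\mathbb Z_{\ge0}^{D+1}:\min_p y_p=0\}$$
the sup metric. By (D1), $\operatorname{asdim}Y\le D$. Choose $Y^1,\dots,Y^m$ as in (D2), with $s$-components of diameter at most an integer $b$. Apply the hypothesis with $r=Db+s$.

The map $h:X\to Y$ with coordinates $h_p(x)=d(x,U_p)$ is $1$-Lipschitz. Sort the coordinates of $h(x)$ in increasing order. Let $I(x)$ be the set of indices preceding the first jump greater than $b$, or all indices if there is no such jump. Then $d(x,U_p)\le Db$ for $p\in I(x)$, so condition 2 gives
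$$p\in I(x),\quad d(x,y)\le s\quad\Longrightarrow\quad d_W(\iota_px,\iota_py)\le2L.\tag{1}$$

If $\|h(x)-h(y)\|\le b$, then one of $I(x),I(y)$ contains the other. Otherwise take $p\in I(x)\setminus I(y)$ and $p'\in I(y)\setminus I(x)$. The function $h_{p'}-h_p$ would be greater than $b$ at $x$ and less than $-b$ at $y$, which is impossible.

Put $M_{D+2}=0$. For $k=D+1,\dots,1$ in turn, make the following choices.

- Put $s_k=2L(M_{k+1}+1)$.
- Choose $W_k^1,\dots,W_k^m\subset W$ as in (D2), with $s_k$-components of diameter at most $B_k$.
- Choose $M_k\ge M_{k+1}$ bounding the cardinality of every subset of $X$ of diameter at most $B_k+2sM_{k+1}$.

Define
$$V^j=\bigl\{x:\ h(x)\in Y^j\ \text{ and }\ \iota_{\min I(x)}(x)\in W^j_{|I(x)|}\bigr\}.$$
A point fails the first condition for at most $D$ values of $j$, and the second for at most $n$. So the $m$ sets $V^j$ cover $X$.

Let $C$ be an $s$-component of $V^j$. Since $h(C)$ has diameter at most $b$, the sets $I(x)$ for $x\in C$ are totally ordered by inclusion. Put $C_k=\{x\in C:|I(x)|\ge k\}$, so that $C_{D+2}$ is empty. We show by descending induction that every $s$-component $E$ of $C_k$ has at most $M_k$ points.

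Let $E'=\{x\in E:|I(x)|=k\}$. If $E'$ is empty, the inductive hypothesis applies. Otherwise $I(x)$ has a constant value $I$ on $E'$, and $p=\min I$ belongs to $I(x)$ for all $x\in E$. On an $s$-chain in $E$ without repeated points, at most $M_{k+1}$ consecutive points lie outside $E'$. Thus $E$ lies within $sM_{k+1}$ of $E'$. Also, by (1), $\iota_p(E')$ lies in a single $s_k$-component of $W_k^j$. Condition 1 gives $\operatorname{diam}E'\le B_k$, so $|E|\le M_k$.

Taking $k=1$ gives $\operatorname{diam}C\le sM_1$. ∎

## 3. The spine and free splittings

Let $F=F_N$ have basis $a_1,\dots,a_N$, where $N\ge2$. Trees are simplicial, with edges of length one. A *free tree* is a tree $G$ with a free cocompact $F$-action and all valences at least $2$. Its *volume* $\operatorname{vol}G$ is the number of orbits of unoriented edges. The graph $G/F$ has at most $2N-2$ vertices of valence at least $3$, and they cut it into at most $3N-3$ segments.

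From now on, $X$ is the set of free trees with all valences at least $3$, up to equivariant isomorphism. Two of them are adjacent if one is obtained from the other by collapsing an invariant set of edges. This is the $1$-skeleton of the spine of Outer space. It is connected and has bounded degree, and $\mathrm{Out}(F)$ acts on it with finite stabilizers and finitely many orbits [CV]. Hence $\operatorname{asdim}X=\operatorname{asdim}\mathrm{Out}(F)$.

Write $[G]\in X$ for the result of erasing the valence-two vertices of a free tree $G$. Let $R\in X$ be the Cayley tree of the chosen basis.

For an edge $e$ of a free tree $G$, let $Z(G,e)$ be the tree obtained by collapsing every edge outside the orbit of $e$. We call such trees, taken up to equivariant isomorphism, *splittings*. They are the one-edge free splittings of $F$. Two properties are immediate.

**(Z1)** Edges meeting at a vertex of valence two define the same splitting.

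**(Z2)** Collapsing or folding edges outside the orbit of $e$ does not change $Z(G,e)$.

Let $X_Z$ be the set of $S\in X$ such that $Z=Z(S,e)$ for some $e$. Thus $[G]\in X_{Z(G,e)}$. Put
$$\delta_k=\operatorname{asdim}\mathrm{Out}(F_k),\qquad \nu=2+\max_{1\le k<N}(\delta_k+\delta_{N-k}).$$

**Lemma 3.** The sets $X_Z$ fall into finitely many $\mathrm{Out}(F)$-orbits, and each has $\operatorname{asdim}\le\nu$.

*Proof.* There are finitely many orbits of pairs $(S,Z)$ with $S\in X_Z$. This proves the first statement. It also shows that $X_Z$ is a finite union of $\mathrm{Stab}(Z)$-orbits, so $\operatorname{asdim}X_Z=\operatorname{asdim}\mathrm{Stab}(Z)$.

We recall the standard description of this stabilizer. A subgroup of index at most two preserves the orientation of the edge of $Z/F$. Represent its elements by the automorphisms fixing a chosen edge of $Z$.

- If $Z$ corresponds to $F=A*B$, these are the automorphisms preserving $A$ and $B$. The subgroup is $\mathrm{Aut}(A)\times\mathrm{Aut}(B)$.
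- If $Z$ is an HNN extension with vertex group $A$ and stable letter $t$, they are the automorphisms preserving $A$ and sending $t$ into $tA$. The subgroup is $A\rtimes\mathrm{Aut}(A)$, where $A$ has rank $N-1$.

Since $\operatorname{asdim}\mathrm{Aut}(F_k)\le\delta_k+1$, both groups have $\operatorname{asdim}\le\nu$ by (D1). ∎

## 4. A canonical folding sequence

Fix once and for all an enumeration $g_1,g_2,\dots$ of $F$.

For $S\in X$, let $*_S$ be the centre of the tripod spanned by the ends $a_1^{+\infty},a_1^{-\infty},a_2^{+\infty}$. This vertex lies on the axis of $a_1$. A collapse $S\to\bar S$ in $X$ sends $*_S$ to $*_{\bar S}$.

Subdivide each edge $[g,ga_j]$ of $R$ into $d_S(*_S,a_j*_S)$ edges. This gives a free tree $G_0=G_0(S)$ with base vertex $o=1$. Let $f:G_0\to S$ be the equivariant map taking $[g,ga_j]$ isometrically onto $[g*_S,ga_j*_S]$.

The *number of gates* at a vertex is the number of distinct images in $S$ of the edges at that vertex. Every vertex of $G_0$ has at least two gates. At $o$ this holds because $*_S$ lies on the axis of $a_1$.

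Suppose $f:G\to S$ and $o\in G$ have been constructed. A *backtrack* on a geodesic of $G$ is a pair of consecutive edges with the same image in $S$.

> **Folding rule.** Take the least $j$ such that $[o,g_jo]$ has a backtrack. Let $(e,e')$ be its first backtrack, counted from $o$. Fold $ge$ with $ge'$ for all $g\in F$.

Write $e=[v,u]$ and $e'=[v,u']$. Since $F$ acts freely on $S$, the edges $e,e'$ lie in different orbits, and so do the vertices $u,u'$. The fold is therefore a homotopy equivalence of quotient graphs, and it lowers the volume by one. Numbers of gates cannot decrease, so the new tree is again a free tree with at least two gates at every vertex.

The fold *creates* the common image $\varepsilon$ of $e$ and $e'$ in the new tree $G'$. The *label* of the fold is the splitting $Z(G',\varepsilon)$.

Any two adjacent edges lie on a translate of some $[o,go]$. So the process stops exactly when $f$ is locally injective, and then $f$ is an isomorphism. We call the trees of this sequence, from $G_0$ to $S$, the *states of $S$*. There is one state of each volume between $\operatorname{vol}S$ and $\operatorname{vol}G_0$. Each state maps onto every later one, and a path that embeds in $S$ embeds in every later state.

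A vertex of a state is *pinned* if it lies in the orbit of $o$ or has at least three gates. Pinned vertices map to pinned vertices. The *depth* $\operatorname{dep}_G(e)$ of an edge is the distance from the closed edge $e$ to the set of pinned vertices. Depth cannot increase on passing to a later state.

A state is *settled* if all its vertices of valence at least $3$ are pinned. Both $G_0$ and $S$ are settled. The pinned vertices cut a settled state into segments, which we call *arcs*. Each arc embeds in $S$, because its interior vertices have valence two and two gates. The edges of an arc lie in distinct orbits.

**Lemma 4.** Let $G\ne S$ be a settled state.

(a) $G$ has at most $3N-3$ orbits of arcs.

(b) The next settled state $G^+$ has volume at least $\frac12\operatorname{vol}G$.

(c) The edges created between $G$ and $G^+$, in order of creation, form an arc of $G^+$. All these folds have the same label.

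*Proof.* Let the rule select the backtrack $(e,e')$ at the vertex $v$ of $\gamma=[o,g_jo]$. The valence of $v$ exceeds its number of gates. It is thus at least $3$, and $v$ is pinned.

Suppose there are $V$ orbits of pinned vertices and $E$ orbits of arcs. The numbers of gates at these $V$ vertices sum to at least $3V-1$. Because of $v$, their valences sum to at least $3V$. Thus $2E\ge3V$, and $E-V=N-1$ gives (a).

The endpoints of $\gamma$ are pinned, so $\gamma$ contains the whole arcs $\alpha,\alpha'$ that leave $v$ along $e,e'$. Let $\beta,\beta'$ be their maximal initial segments with the same image in $S$, and let $\ell$ be their common length.

The $2\ell$ edges of $\beta$ and $\beta'$ lie in distinct orbits. This is clear if $\alpha,\alpha'$ are in different orbits. Otherwise $\alpha=[v,gv]$ and $\alpha'=[v,g^{-1}v]$ for some $g\ne1$. Then $\ell$ is the distance in $S$ from $f(v)$ to the axis of $g$, which is less than half the length of $\alpha$. So $\beta$ and $g\beta'$ are disjoint subsegments of $\alpha$. In either case $2\ell\le\operatorname{vol}G$.

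We claim that the next $\ell$ folds identify $\beta$ with $\beta'$, edge by edge. The first fold changes a geodesic by deleting the translates of the pair $(e,e')$ that it contains. Indeed, what remains has no repeated edge and is therefore a geodesic. Paths without backtracks stay without backtracks. If $\ell\ge2$, the second edges of $\beta$ and $\beta'$ survive, so they form the first backtrack of the new $[o,g_jo]$. Repeating this argument proves the claim.

After fewer than $\ell$ of these folds, the far end of the identified segment has valence three and is not pinned. So the intermediate states are not settled. After $\ell$ folds that end is pinned: either it is the image of an endpoint of $\alpha$ or $\alpha'$, or it has three gates by maximality of $\ell$. The interior vertices of the identified segment have valence two and are not pinned. Every other vertex is the image of a pinned vertex or still has valence two.

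This state is therefore $G^+$, and the identified segment is an arc. The labels agree by (Z2) and (Z1). ∎

We call the folds between consecutive settled states a *block*. By (b):
$$\text{if }3N\le K\le\operatorname{vol}G_0,\text{ the first settled state of volume}\le K\text{ has volume}\ge K/2.\tag{2}$$

The purpose of the folding rule is that it commutes with collapses. Let $\pi:S\to\bar S$ be a collapse in $X$. An edge of a state $G$ of $S$ is *dead* if its image in $S$ is collapsed by $\pi$, and *live* otherwise. A fold is dead or live according to the edges it folds. Let $q:G\to\bar G$ collapse the dead edges. The tree $\bar G$ has an induced base vertex and an induced map to $\bar S$. Put
$$c=4N^2.$$

**Lemma 5.**

(a) As $G$ runs through the states of $S$, the tree $\bar G$ runs through all the states of $\bar S$. A dead fold leaves $\bar G$ unchanged. A live fold induces the next fold of $\bar G$, with the same label.

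(b) Every geodesic of dead edges has length less than $c$, and $\operatorname{vol}\bar G\le\operatorname{vol}G\le c\operatorname{vol}\bar G$.

(c) If $G$ is settled and $e$ is live, then
$$\operatorname{dep}_{\bar G}(qe)\le\operatorname{dep}_G(e)\le c\,(\operatorname{dep}_{\bar G}(qe)+1).$$

*Proof.* (a) Since $\pi(*_S)=*_{\bar S}$, the tree $G_0(S)$ collapses to $G_0(\bar S)$. A dead fold takes place inside fibres of $q$, so it does not affect $\bar G$.

Suppose the rule selects a live backtrack $(e,e')$ on $[o,g_jo]$. If a geodesic of $G$ embeds in $S$, then its image in $\bar G$ embeds in $\bar S$. Apply this to $[o,g_io]$ for $i<j$, and to the initial segment of $[o,g_jo]$ ending with $e$. It follows that the rule in $\bar G$ selects $(qe,qe')$. The labels agree by (Z2). Finally, the last state $S$ collapses to the last state $\bar S$.

(b) The actions on $\bar S$ and $\bar G$ are free, so the fibres of $\pi$ and $q$ embed in $S/F$ and $G/F$ respectively. Hence a fibre of $\pi$ has diameter at most $2N-3$, and a fibre of $q$ contains at most $2N-2$ vertices of valence at least $3$ in $G$. These vertices cut a dead geodesic into at most $2N-1$ pieces, each of which embeds in a fibre of $\pi$. Its length is at most $(2N-1)(2N-3)<c$.

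Similarly, if a segment of $G/F$ with valence-two interior vertices has $t$ live edges, then it has at most $2N(t+1)$ edges in total. Since $\operatorname{vol}\bar G\ge N$,
$$\operatorname{vol}G\le2N(\operatorname{vol}\bar G+3N-3)\le8N\operatorname{vol}\bar G\le c\operatorname{vol}\bar G.$$

(c) We show that $q$ maps the pinned set of $G$ onto that of $\bar G$. The base orbits correspond.

Suppose $v$ has three gates. Since every vertex has at least two gates, there are three rays from $v$ whose union embeds in $S$. Each contains a live edge by (b). Their first live edges give three gates at $q(v)$.

Conversely, suppose a vertex of $\bar G$ has valence at least $3$. Its fibre has at least three outgoing edges, so it contains a vertex of valence at least $3$ in $G$. That vertex is pinned because $G$ is settled.

By (b), a geodesic with $t$ live edges has length at most $c(t+1)$, and its image has length $t$. The inequalities follow. ∎

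## 5. Words of splittings

Fix an integer $J\ge1$. For $0\le i\le J$ put
$$k_i=(4c)^i,\qquad K_i=(4c)^{2J+1-i}.$$
Thus $k_0<\dots<k_J<K_J<\dots<K_0$.

A state is *early* if its volume is at least $K_0$. If $S$ has an early state, let $S[i]$ denote its state of volume $K_i$. An edge of an early state is *$i$-deep* if its image in $S[i]$ has depth greater than $k_i$. This property is $F$-invariant and depends only on the image of the edge in $S[0]$. Since depth cannot increase, an $(i+1)$-deep edge is $i$-deep. Moreover,
$$\text{every early state has a }J\text{-deep edge.}\tag{3}$$
To see this, cut $S[J]/F$ at its base vertex and its vertices of valence at least $3$. This gives at most $3N-2$ segments, none with a pinned interior vertex. One has length at least $K_J/(3N)\ge2k_J+3$. A middle edge of that segment has depth greater than $k_J$, and it has a preimage in every early state.

Let $G$ be an early state of $S$. A fold performed before $G$ is *$i$-deep* if the edge it creates is $i$-deep, or equivalently if the edges it folds are. List the labels of these folds in order, and replace each run of equal consecutive labels by one copy. Call the resulting word
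$$w_i(S,G).$$
We also define $w_i(S,G_0)$ to be the empty word when $G_0$ is not early.

Write $u\preceq w$ if $u$ is a subsequence of $w$, not necessarily a consecutive one. This is a partial order on finite words. If there is a non-decreasing, label-preserving map from one list to another, then the words obtained by merging runs are related by $\preceq$. In particular, $w_{i+1}(S,G)\preceq w_i(S,G)$.

For a non-empty word $w$ with last letter $Z$, put $X_w=X_Z$. For the empty word, let $X_\emptyset$ be the union of the $N$ sets $X_{Z(R,e)}$.

**Lemma 6.** If $G$ is early or $G=G_0$, then $[G]\in X_{w_i(S,G)}$.

*Proof.* This is clear for $G_0$, since $[G_0]=R$. Let $G$ be early.

If there is an $i$-deep fold before $G$, consider the edge created by the last one. It is $i$-deep, so its orbit takes part in no further fold before $G$. By (Z2), its image in $G$ still defines the last letter of the word.

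If there is no such fold, apply the same argument to an $i$-deep edge of $G_0$, which exists by (3). ∎

**Lemma 7.** Let $S\to\bar S$ be a collapse in $X$. Let $G$ be a state of $S$ such that $G$ and $\bar G$ are both early. For $0\le i<J$,
$$w_{i+1}(\bar S,\bar G)\preceq w_i(S,G)\qquad\text{and}\qquad w_{i+1}(S,G)\preceq w_i(\bar S,\bar G).$$

*Proof.* By (2), $S$ has a settled state $M$ with volume in $[K_i/2,K_i]$. By Lemma 5(b), $\operatorname{vol}\bar M\in[K_{i+1},K_i]$. So $M$ lies between $S[i]$ and $S[i+1]$, and $\bar M$ lies between $\bar S[i]$ and $\bar S[i+1]$. Consequently, in either sequence, an $(i+1)$-deep edge has depth greater than $k_{i+1}$ in this intermediate state, and an edge with depth greater than $k_i$ there is $i$-deep.

Take an $(i+1)$-deep fold before $\bar G$. By Lemma 5(a), it comes from a live fold before $G$ with the same label. Let $\varepsilon$ be the image in $M$ of the edge which that fold creates. Then
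$$\operatorname{dep}_M(\varepsilon)\ge\operatorname{dep}_{\bar M}(q\varepsilon)>k_{i+1},$$
so the live fold is $i$-deep. This proves the first relation.

Now take an $(i+1)$-deep fold $\varphi$ before $G$, and let $\varepsilon$ be the image in $M$ of the edge it creates. Thus $\operatorname{dep}_M(\varepsilon)>4ck_i$. Since $M$ is settled, the block containing $\varphi$ is complete by the time $M$ is reached. By Lemma 4(c), the edges created by this block map, in order, to a geodesic of $M$ that starts at a pinned vertex. More than $c$ edges precede $\varepsilon$ on this geodesic. By Lemma 5(b), one of the $c$ consecutive edges ending with $\varepsilon$ is live.

Let $\varphi'$ be the last live fold not later than $\varphi$. We have shown that it exists and belongs to the same block, so it has the same label. Its edge $\varepsilon'$ in $M$ satisfies
$$\operatorname{dep}_M(\varepsilon')>4ck_i-c\ge c(k_i+1).$$
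Lemma 5(c) gives $\operatorname{dep}_{\bar M}(q\varepsilon')>k_i$. Hence $\varphi'$ induces an $i$-deep fold before $\bar G$. The assignment $\varphi\mapsto\varphi'$ is non-decreasing and preserves labels. This proves the second relation. ∎

The next lemma is our form of the Coulbois–Hilion count. Its bound depends neither on $J$ nor on the number of folds.

**Lemma 8.** If $G$ is early and settled, then $w_i(S,G)\ne w_{i+1}(S,G)$ for at most $3N-4$ values of $i\in\{0,\dots,J-1\}$.

*Proof.* Let $A_i$ be the set of orbits of arcs of $G$ that contain an $i$-deep edge. By (3) and Lemma 4(a),
$$A_0\supseteq A_1\supseteq\dots\supseteq A_J\ne\emptyset,\qquad |A_0|\le3N-3.$$
So at most $3N-4$ of these inclusions are strict.

The folds before $G$ form complete blocks. The arc created by a block maps to a geodesic of $G$ with pinned endpoints, hence to a union of whole arcs of $G$. The block contains an $i$-deep fold exactly when the orbit of one of these arcs belongs to $A_i$. All folds of a block have the same label, and runs of equal labels are merged. Therefore $A_i=A_{i+1}$ implies $w_i(S,G)=w_{i+1}(S,G)$. ∎

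Let $T$ be the tree whose vertices are the finite words in the alphabet of splittings. Each non-empty word is joined to the word obtained by deleting its last letter.

**Proposition 9.** For every integer $r\ge1$ there are non-empty sets $U_0,\dots,U_{3N-4}$ covering $X$, maps $\sigma_p:X\to T$, and a constant $L$ with the following properties.

(a) Every $S\in X$ is within distance $L$ of $X_{\sigma_p(S)}$, for every $p$.

(b) If $S\in U_p$ and $d(S,S')\le r$, then the geodesic from $\sigma_p(S)$ to $\sigma_p(S')$ has length at most $L$, and $S'$ is within distance $L$ of $X_w$ for every vertex $w$ on it.

*Proof.* Take
$$J=2r(3N-3),\qquad i_p=(2p+1)r,\qquad K=2c^rK_0.$$

Consider the pairs $(S,[H])$ where $H$ is a state of $S$ of volume at most $c^rK$. They fall into finitely many $\mathrm{Out}(F)$-orbits, because the orbit is determined by the map $H/F\to S/F$. This map takes edges to edges, and both graphs have bounded size. So we can choose $L\ge c^rK$ with
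$$d(S,[H])\le L\quad\text{for all such pairs.}\tag{4}$$

Let $G(S)$ be the first settled state of $S$ with volume at most $K$. Call $S$ *small* if $\operatorname{vol}G_0(S)<K$; in that case $G(S)=G_0(S)$. Otherwise (2) gives $\operatorname{vol}G(S)\ge c^rK_0$, so $G(S)$ is early. In both cases we can define
$$\sigma_p(S)=w_{i_p}(S,G(S)).$$
Lemma 6 and (4) give (a).

Let $U_p$ consist of all small $S$, together with all other $S$ for which
$$w_{i_p-r}(S,G(S))=w_{i_p+r}(S,G(S)).\tag{5}$$
Each $U_p$ contains the small tree $R$. The $3N-3$ intervals $[i_p-r,i_p+r)$ are disjoint, so the sets $U_p$ cover $X$ by Lemma 8.

To prove (b), write $i=i_p$ and choose a path of length $t\le r$ from $S$ to $S'$ in $X$. By Lemma 5(a), we can choose a state at each vertex of this path, starting with $G(S)$, so that consecutive states are related by collapse. If $S$ is small, choose the initial states throughout. Let $G'$ be the resulting state of $S'$. By Lemma 5(b), $\operatorname{vol}G'\le c^rK$. We claim that
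$$w_i(S',G')=\sigma_p(S).\tag{6}$$

If $S$ is small, both words are empty. Otherwise all the chosen states are early, by Lemma 5(b). Applying Lemma 7 along the path gives
$$w_{i+t}(S,G(S))\ \preceq\ w_i(S',G')\ \preceq\ w_{i-t}(S,G(S)).$$
By (5) and monotonicity in the index, both outer words equal $\sigma_p(S)$. This proves (6).

Finally, let $H$ run through the states of $S'$ between $G'$ and $G(S')$. Each is early or initial and has volume at most $c^rK$, so there are at most $L$ of them. Each fold either leaves $w_i(S',H)$ unchanged or appends one letter. By (6), these words are exactly the vertices of the geodesic between $\sigma_p(S)$ and $\sigma_p(S')$. Lemma 6 and (4) now give (b). ∎

## 6. Proof of the Theorem

The group $\mathrm{Out}(F_1)$ is finite and $\mathrm{Out}(F_2)\cong GL_2(\mathbb Z)$ is virtually free. So $\delta_1=0$ and $\delta_2=1$. Let $N\ge3$, and assume that $\delta_k$ is finite for all $k<N$. Then $\nu$ is finite.

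Given $r$, take $U_p$, $\sigma_p$ and $L$ from Proposition 9. For $w\in T$, let $P_w$ be the closed $L$-neighbourhood of $X_w$, together with the point $R$. By Lemma 3 and (D1), these neighbourhoods have $\operatorname{asdim}\le\nu$. They fall into finitely many isometry classes, so the bound is uniform. Adding one point replaces a bound $B(s)$ by at most $2B(s)+2s$. Hence the sets $P_w$ have $\operatorname{asdim}\le\nu$ uniformly. By Lemma 1, their tree of spaces $W$ has $\operatorname{asdim}W\le\nu+1$.

By Proposition 9(a), we can define
$$\iota_p:X\to W,\qquad \iota_p(S)=(\sigma_p(S),S).$$
The projection $W\to X$ is $1$-Lipschitz, so $\iota_p$ does not decrease distances.

Suppose $S\in U_p$ and $d(S,S')\le r$. By Proposition 9(b), we can move in $W$ from $(\sigma_p(S),S)$ to $(\sigma_p(S),S')$, and then along the geodesic of $T$ to $(\sigma_p(S'),S')$. Thus $d_W(\iota_pS,\iota_pS')\le r+L$.

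Lemma 2 therefore applies with $D=3N-4$ and $n=\nu+1$. It gives
$$\delta_N\le3N-3+\nu=3N-1+\max_{1\le k<N}(\delta_k+\delta_{N-k}).\tag{7}$$
By induction, every $\delta_N$ is finite.

Put $b_1=0$ and $b_N=(3N^2+N)/2-6$ for $N\ge2$. Then $b_2=1$, and $b_N-b_{N-1}=3N-1$ for $N\ge3$. The increments increase, so $b_k+b_{N-k}\le b_1+b_{N-1}=b_{N-1}$ for $1\le k<N$. Induction using (7) gives $\delta_N\le b_N$. ∎
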